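\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\kk}{\mathfrak k}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ch}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\Dre}{\Delta_+^{\mathrm{re}}}
\newcommand{\Dim}{\Delta_+^{\mathrm{im}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}

\title[The Kazhdan-Lusztig formula for Borcherds-Cartan matrices]
{The Kazhdan-Lusztig formula for arbitrary Borcherds-Cartan matrices}
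\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 17B67, Secondary 17B10, 14M15}

\begin{document}

\begin{abstract}
We prove the Kazhdan-Lusztig multiplicity formula for the Lie algebra of any generalized Cartan matrix, and more generally of any Borcherds-Cartan matrix, without assuming that the matrix is symmetrizable (Theorem~\ref{KL}). It holds for every highest weight whose shifted real part is interior to the Tits cone. The main step is to show that, in this region, the Shapovalov determinant vanishes only on the hyperplanes attached to real roots (Theorem~\ref{zerofree}).
\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be the Lie algebra attached to a generalized Cartan matrix, or to a Borcherds-Cartan matrix, $A$. Perverse sheaves enter its representation theory in two ways. The first is Lusztig's canonical basis \cite{Lu}, which Kang and Schiffmann \cite{KS} extended to symmetric Borcherds-Cartan matrices. Li and Lin \cite{LL} proved that this basis does not depend on the imaginary diagonal entries of $A$, although the scalar product does, and they raised the problem of going beyond symmetric matrices. The second is the Kazhdan-Lusztig formula \cite{KL1}, which computes the characters of irreducible highest weight modules from the intersection cohomology of Schubert varieties. Both theories have been developed under a symmetry hypothesis on $A$. In this paper we remove that hypothesis from the second theory.

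The Kazhdan-Lusztig formula was proved in finite type in \cite{BB,BK}, and was formulated for Kac-Moody algebras in \cite{DGK}. For symmetrizable $A$ it was proved by Kashiwara and Tanisaki \cite{Ka,KT} and by Casian \cite{C}. Fiebig \cite{F1,F2} gave another approach, and Naito \cite{N} treated symmetrizable Borcherds-Cartan matrices. All these proofs depend on the Casimir operator, which tells which irreducible modules can occur in a Verma module (\cite{KK}).

When $A$ is not symmetrizable there is no Casimir operator. Kumar and Mathieu (\cite{Ku,M1}) computed the character of the largest integrable quotient of a Verma module, and Joseph and Lamprou \cite{JL} obtained a character formula for crystals. These results do not determine the characters of irreducible modules; see \cite[\S 9]{JL}.

Write $M(\lambda)$ and $L(\lambda)$ for the Verma module and the irreducible module of highest weight $\lambda-\rho$. Let $X^\circ$ be the interior of the Tits cone, and let $A$ be arbitrary. Our first main result (Theorem~\ref{zerofree}) says that on the domain $\re\lambda\in X^\circ$ the Shapovalov determinant vanishes only on the hyperplanes attached to real roots. The Jantzen sum formula and the Bernstein-Gelfand-Gelfand theorem follow (Corollary~\ref{BGG}). Our second main result (Theorem~\ref{KL}) is the formula
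\[
[M(y\lambda):L(w\lambda)]=P_{y,w}(1).
\]
It covers singular and non-integral weights, and it determines $\ch L(\mu)$ whenever $\re\mu\in X^\circ$. Integrable modules occur only in the case $w=1$.

The difficulty is that the Shapovalov determinant is no longer a product of linear factors (see Section~\ref{comments}). We do not compute the nonlinear factors. Instead we locate their zeros. We adjoin a vertex to the Dynkin diagram and prove two trace identities in the larger algebra. They replace the Casimir operator and use no invariant form. Combined with positivity, they show that a singular vector arising from an unwanted zero must annihilate the highest vector of a certain integrable module. This property spreads over the whole hypersurface of zeros, and so to its points at infinity. There the singular vector lies in the enveloping algebra of a subalgebra with only imaginary roots, and we show that the property fails.

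To deduce the second result we use sheaves on moment graphs, following Soergel \cite{So}, Braden and MacPherson \cite{BM} and Fiebig \cite{F2}. We use a Whittaker functional, an idea that goes back to Backelin \cite{Ba} in finite type, and we need no translation functors.

Section 2 fixes the notation, and Section 3 proves the positivity statements. Section 4 splits off the real factors of the Shapovalov determinant. Section 5 contains the trace identities. The two main results are proved in Sections 6 and 7.

\section{Generalized Kac-Moody algebras}

\subsection{Borcherds-Cartan matrices}
Let $I$ be a finite set. A real matrix $A=(a_{ij})_{i,j\in I}$ is a \emph{Borcherds-Cartan matrix} if
\begin{enumerate}
\item $a_{ii}=2$ or $a_{ii}\le 0$, and $a_{ij}\le 0$ for $i\neq j$;
\item $a_{ij}\in\Z$ whenever $a_{ii}=2$;
\item $a_{ij}=0$ if and only if $a_{ji}=0$.
\end{enumerate}
Put $I^+=\{i\mid a_{ii}=2\}$ and $I^-=I\setminus I^+$. Generalized Cartan matrices are those with $I^-=\emptyset$.

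Choose a real vector space $\h_\R$ of finite dimension at least $2$, with linearly independent families $h_i\in\h_\R$ and $\alpha_i\in\h_\R^*$ such that $\alpha_j(h_i)=a_{ij}$. Let $\h$ be its complexification. Take the Lie algebra generated by $\h$, $e_i$, $f_i$ with the relations
\[
[\h,\h]=0,\quad [h,e_i]=\alpha_i(h)e_i,\quad [h,f_i]=-\alpha_i(h)f_i,\quad [e_i,f_j]=\delta_{ij}h_i .
\]
Let $\g=\g(A)=\n^-\oplus\h\oplus\n^+$ be its quotient by the largest ideal that meets $\h$ trivially. By \cite[Lemmas 1.5, 1.6]{K}, an element of $\n^-$ commuting with all $e_i$ is zero, and the support of a root is connected.

Let $\sigma$ be the linear anti-automorphism of $\g$ which fixes $\h_\R$ and exchanges $e_i$ and $f_i$. Let $x\mapsto x^*$ be the conjugate-linear one with the same properties. We put $Q_+=\sum_i\Z_{\ge0}\alpha_i$, and fix $\omega_i\in\h_\R^*$ with $\omega_i(h_j)=\delta_{ij}$.

\subsection{Roots and the Tits cone}\label{roots}
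The Weyl group $W$ is generated by the reflections $s_i$, $i\in I^+$. Each $w\in W$ lifts to an automorphism of $\g$ commuting with $*$. Let $\Dre$ be the set of positive roots conjugate to some $\alpha_i$ with $i\in I^+$. Such a root $\alpha$ has multiplicity one, and we denote its coroot by $\alpha^\vee$. The other positive roots form a $W$-stable set $\Dim$. Let
\[
\Ch=\{\xi\in\h_\R^*\mid \xi(h_i)>0\text{ for all }i\in I\},\qquad X=W\overline{\Ch}.
\]
We have $wh_j\in h_j+\sum_{i\in I^+}\R_{\ge0}h_i$ for $j\in I^-$. Hence $X$ is cut out from the Tits cone of the submatrix on $I^+$ by the inequalities $\xi(wh_j)\ge0$. By \cite[Proposition 3.12]{K}, $X$ is convex, and the points of its interior $X^\circ$ have finite stabilizers. Each $\alpha^\vee$ takes both signs on $X^\circ$, so it vanishes somewhere on $X^\circ$.

We call $\nu\in\overline\Ch$ \emph{dominant} if $\nu(h_i)\in\Z$ for all $i\in I^+$. Suppose that $W\beta\subseteq Q_+$ and that $\beta$ has minimal height in $W\beta$. Then $-\beta$ is dominant. This applies in particular to the orbits in $\Dim$.

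A root in $\Dim$ is called \emph{null} if it is conjugate to a root $\gamma$ with $\gamma(h_i)=0$ for all $i$ in $S=\supp\gamma$. In this case either $S\subseteq I^+$ is of affine type, or $S=\{j\}$ and $a_{jj}=0$. The submatrix on $S$ is then symmetrizable, and the imaginary roots supported on $S$ are multiples of one root $\delta_S$. The brackets of their root spaces with the opposite ones are multiples of one element $K_S\in\sum_{i\in S}\R_{>0}h_i$.

\subsection{Verma modules}
Let $\rho=\sum_{i\in I^+}\omega_i$. We denote by $M(\lambda)$ the Verma module of highest weight $\lambda-\rho$, by $m_\lambda$ its generator, and by $L(\lambda)$ its irreducible quotient. For dominant $\nu$ we write $V(\nu)=L(\nu+\rho)$, with highest vector $v_\nu$.

Let $U=U(\n^-)$, let $U_\beta$ be its subspace of weight $-\beta$, and put $N(\beta)=\dim U_\beta$. We call $u\in U_\beta$ \emph{$\lambda$-singular} if $\n^+um_\lambda=0$. Let $\psi:U\to\C$ be the algebra homomorphism with $\psi(f_i)=1$ for all $i$. The \emph{Shapovalov determinant} $D_\beta(\lambda)$ is the determinant of the contravariant form on $U_\beta m_\lambda$.

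Let $e\in\n^+$ and $x_1,\dots,x_d\in\n^-$ be root vectors. For $J=\{j_1<\dots<j_s\}$ put $e_J=[\cdots[e,x_{j_1}],\dots,x_{j_s}]$, and let $x_{J^c}$ be the ordered product of the remaining $x_j$. Then $ex_1\cdots x_d=\sum_Jx_{J^c}e_J$. So the action of $e$ on $U\cong M(\lambda)$ is an affine function of $\lambda$, with linear part
\begin{equation}\label{linear}
\partial_\lambda(e)(x_1\cdots x_d)=\sum_J\lambda(e_J)\,x_{J^c}.
\end{equation}
Here $\lambda$ is extended to $\g$ by zero on the root spaces.

\section{Positivity}

\subsection{A symmetrizable cover}
For $x\in\g_{-\gamma}$ we put $h_x=[x^*,x]\in\h_\R$. The next proof unfolds the Dynkin diagram to a cover. This is a familiar device; see \cite{W} for a version with infinite covers.

\begin{lem}\label{unitary}
\begin{enumerate}
\item For dominant $\nu$, the contravariant Hermitian form on $V(\nu)$ is positive definite.
\item If $\gamma>0$ and $0\ne x\in\g_{-\gamma}$, then $h_x\in\sum_{i\in\supp\gamma}\R_{>0}h_i$.
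\end{enumerate}
\end{lem}

\begin{proof}
For symmetrizable matrices this is due to Kac and Peterson \cite[Theorem 11.7]{K} and to Borcherds (\cite{Bo}, \cite[\S 11.13]{K}). We reduce to that case.

Define a matrix $\tilde A$ on $\tilde I=I\times\R_{>0}$ as follows. Its entry at $((i,d),(j,d'))$ is $a_{ij}$ if $da_{ij}=d'a_{ji}$, and is zero otherwise. This is a Borcherds-Cartan matrix, symmetrized by $(i,d)\mapsto d$, and each vertex has finitely many neighbours. Let $\tilde V$ be the irreducible module whose highest vector $\tilde v$ has weight $\nu(h_i)$ at $(i,1)$ and zero at all other vertices. It is the union of the corresponding modules for the finite subsets of $\tilde I$, so its Hermitian form is positive definite.

Each vector of $\tilde V$ is killed by $e_p,f_p,h_p$ for all but finitely many $p\in\tilde I$. Hence the operators
\[
E_i=\sum_de_{(i,d)},\qquad F_i=\sum_df_{(i,d)},\qquad H_i=\sum_dh_{(i,d)}
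\]
are defined on $\tilde V$. They satisfy $[E_i,F_j]=\delta_{ij}H_i$, $[H_i,F_j]=-a_{ij}F_j$, $E_i\tilde v=0$ and $H_i\tilde v=\nu(h_i)\tilde v$, and $E_i$ is adjoint to $F_i$. These rules determine the contravariant form. So the vectors $F_{i_1}\cdots F_{i_n}\tilde v$ have the same inner products as the vectors $f_{i_1}\cdots f_{i_n}v_\nu$. This proves (1).

Clearly $h_x$ lies in the span of the $h_i$ with $i\in\supp\gamma$, and the coefficient of $h_i$ is $\|xv_{\omega_i}\|^2$. Write $x$ as a Lie polynomial in the $f_i$ and substitute $F_i$ for $f_i$. We get a formal sum $\sum\tilde x_{\tilde\gamma}$ of root vectors, indexed by the lifts $\tilde\gamma$ of $\gamma$, and
\[
\|xv_\nu\|^2=\sum_{\tilde\gamma}\|\tilde x_{\tilde\gamma}\tilde v\|^2 .
\]
For $\nu=\sum_j\omega_j$, no nonzero root vector in $\n^-$ kills $v_\nu$, because one of minimal height would commute with all $e_j$. So some $\tilde x_{\tilde\gamma}$ is nonzero. The automorphisms $(j,d)\mapsto(j,td)$ of $\tilde I$ permute the $\tilde x_{\tilde\gamma}$. Given $i\in\supp\gamma$, we may therefore assume that $(i,1)\in\supp\tilde\gamma$. For $\nu=\omega_i$, the symmetrizable case of (2) now gives $\tilde x_{\tilde\gamma}\tilde v\neq0$.
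\end{proof}

\subsection{Forms on root spaces}
For $\xi\in\h^*$ and $\gamma>0$, let $B_\gamma(\xi)$ be the symmetric form $(x,x')\mapsto\xi([\sigma x,x'])$ on $\g_{-\gamma}$. Let $d_\gamma(\xi)$ be its determinant in a real basis. For real $\xi$ the associated Hermitian form is $x\mapsto\xi(h_x)$. Up to nonzero constants, $d_\alpha=\alpha^\vee$ for $\alpha\in\Dre$, and $d_{w\gamma}(w\xi)=d_\gamma(\xi)$ for $\gamma\in\Dim$.

\begin{lem}\label{forms}
Let $\gamma\in\Dim$.
\begin{enumerate}
\item $B_\gamma(\xi)$ is positive definite for all $\xi\in X^\circ$. In particular, no $\alpha^\vee$ divides $d_\gamma$.
\item If $\gamma$ is not null, then $B_\gamma(-\gamma)$ is positive definite.
\item If $\gamma$ is a multiple of $w\delta_S$, then $d_\gamma$ is proportional to a power of $wK_S$. Otherwise $wK_S$ does not divide $d_\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $0\neq x\in\g_{-\gamma}$. Lemma~\ref{unitary}, applied to the $W$-conjugates of $x$, shows that $h_x$ is a nonzero linear form which is nonnegative on $X$. This gives (1).

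For (2) we may assume that $-\gamma$ is dominant. Then $-\gamma(h_i)>0$ for some $i\in\supp\gamma$, so $-\gamma(h_x)>0$.

For (3) we may assume that $w=1$. The first assertion is clear. If $\gamma$ is not a multiple of $\delta_S$, then $\supp\gamma\not\subseteq S$. So $d_\gamma$ is nonzero at $\sum_{i\notin S}\omega_i$, where $K_S$ vanishes.
\end{proof}

\section{The real factors of the Shapovalov determinant}

The arguments of this section are classical (\cite{Sh,KK,MFF}). We give them to show that they need no invariant form.

\subsection{Reflections of singular vectors}
Let $i\in I^+$ and $f=f_i$. Since $\ad f$ is locally nilpotent, we can invert $f$ in $U$ and in $U(\g)$. For $u\in U_\beta$ and $\mu=\lambda-\beta$, put
\[
u'=\sum_{k\ge0}\binom{\mu(h_i)}{k}(\ad f)^k(u)\,f^{-\beta(h_i)-k}\in U[f^{-1}].
\]
Note that $\psi(u')=\psi(u)$.

\begin{lem}\label{reflect}
\begin{enumerate}
\item If $u\neq0$ is $\lambda$-singular and $\lambda(h_i)\notin\Z$, then $u'$ is a nonzero $s_i\lambda$-singular element of $U_{s_i\beta}$.
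\item For any $\lambda$, the space $\Hom(M(\mu),M(\lambda))$ embeds in $\Hom(M(s_i\mu),M(\lambda'))$, where $\lambda'$ is $\lambda$ or $s_i\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
The rule $f^zxf^{-z}=\sum_k\binom zk(\ad f)^k(x)f^{-k}$ defines an action of $\C$ on $U(\g)[f^{-1}]$ (\cite[Lemma 4.3]{M2}). So we may adjoin complex powers of $f$ to $U(\g)$ and to $M(\lambda)$. If $m$ is a singular vector of weight $\mu-\rho$, then $f^{\mu(h_i)}m$ is singular of weight $s_i\mu-\rho$. Thus $m'=f^{\lambda(h_i)}m_\lambda$ generates a copy of $M(s_i\lambda)$, and
\[
f^{\mu(h_i)}um_\lambda=u'm'
\]
is a nonzero singular vector of $M(s_i\lambda)[f^{-1}]$. This module equals $M(\lambda)[f^{-1}]$ when $\lambda(h_i)\in\Z$.

It remains to check the following: if $\lambda'(h_i)$ is not a negative integer, then every vector of $M(\lambda')[f^{-1}]$ killed by $e_i$ lies in $M(\lambda')$. Write the vector as $\sum_{n\ge -k}x_nf^nm_{\lambda'}$ with $x_{-k}\neq0$. Here the $x_n$ lie in the enveloping algebra of the $\ad e_i$-stable subalgebra $\bigoplus_{\gamma\ne\alpha_i}\g_{-\gamma}$ of $\n^-$. Applying $e_i$ produces the term $-k(\lambda'(h_i)+k)x_{-k}f^{-k-1}m_{\lambda'}$, which is nonzero if $k>0$.
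\end{proof}

\begin{lem}\label{theta}
Let $\alpha\in\Dre$ and $n\ge1$. On the hyperplane $\lambda(\alpha^\vee)=n$ there is a polynomial function $\theta_{\alpha,n}$ with values in $U_{n\alpha}$, such that $\theta_{\alpha,n}(\lambda)$ is $\lambda$-singular and $\psi(\theta_{\alpha,n}(\lambda))=1$.
\end{lem}

\begin{proof}
Put $\theta_{\alpha_i,n}=f_i^n$. If $\alpha$ is not simple, choose $i$ such that $s_i\alpha$ has smaller height, and put $\theta_{\alpha,n}(\lambda)=\theta_{s_i\alpha,n}(s_i\lambda)'$. This is a polynomial function with values in $U[f^{-1}]$. By Lemma~\ref{reflect}, its value lies in $U$ and is $\lambda$-singular when $\lambda(h_i)\notin\Z$. Such $\lambda$ are dense in the hyperplane.
\end{proof}

\subsection{A factorization of $D_\beta$}
We write $p^{\mathrm{top}}$ for the homogeneous part of highest degree of a polynomial $p$.

\begin{prop}\label{factor}
We have
\[
D_\beta(\lambda)=D^{\mathrm{im}}_\beta(\lambda)\prod_{\alpha\in\Dre}\prod_{n\ge1}(\lambda(\alpha^\vee)-n)^{N(\beta-n\alpha)},
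\]
where $D_\beta^{\mathrm{im}}$ is a polynomial whose top part is a nonzero constant times a product of polynomials $d_\gamma$ with $\gamma\in\Dim$.
\end{prop}

\begin{proof}
The pairing of two PBW monomials of degrees $k$ and $l$ has degree at most $\min(k,l)$ in $\lambda$. For $k=l$, formula (\ref{linear}) shows that its part of degree $k$ is the form on $S^k(\n^-)$ induced by the $B_\gamma(\lambda)$. So $D_\beta^{\mathrm{top}}$ is the determinant of the induced form on $S(\n^-)$ in weight $-\beta$. This is proportional to $\prod_{\gamma>0}\prod_{n\ge1}d_\gamma^{N(\beta-n\gamma)}$.

On the hyperplane $\lambda(\alpha^\vee)=n$, the radical of the contravariant form contains $U_{\beta-n\alpha}\theta_{\alpha,n}(\lambda)m_\lambda$. Hence $(\lambda(\alpha^\vee)-n)^{N(\beta-n\alpha)}$ divides $D_\beta$.
\end{proof}

\section{A substitute for the Casimir operator}

\subsection{Adjoining a vertex}\label{adjoin}
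Let $\nu$ be dominant. Extend $A$ to a Borcherds-Cartan matrix $\hat A$ on $I\sqcup\{0\}$ by
\[
a_{00}=2,\qquad a_{i0}=-\nu(h_i),\qquad
a_{0i}=\begin{cases}-1&\text{if }\nu(h_i)\neq0,\\ 0&\text{otherwise.}\end{cases}
\]
Let $\hat\g=\g(\hat A)$, with Cartan subalgebra $\hat\h$. The $f_i$ with $i\in I$ commute with $e_0$, so they generate a copy of $\n^-$ in $\hat\g$. In the same way $\n^+\subseteq\hat\g$. We stress that $\n^\pm$ still denote the subalgebras belonging to $A$.

For $u\in U$ write $uf_0=(\ad u)(f_0)$. Then $\hat\g_{-\alpha_0-\beta}=U_\beta f_0$ for $\beta\in Q_+$. The vector $f_0$ is killed by $\ad\n^+$, and $[h_i,f_0]=\nu(h_i)f_0$ for $i\in I$. So $uf_0=0$ implies $uv_\nu=0$.

For $x\in\hat\g_{-\alpha_0-\beta}$ and $z\in\hat\g_{\alpha_0+\beta}$ we define
\[
T_+(z,x)=\Tr_{\n^+}(\ad z\,\ad x),\qquad T_-(z,x)=\Tr_{\n^-}(\ad x\,\ad z).
\]
Only the root spaces $\g_{\pm\gamma}$ with $\gamma\le\beta$ contribute, so these traces are finite sums. Applying $*$ gives $T_-(x^*,x)=\overline{T_+(x^*,x)}$.

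\subsection{Two trace identities}
Let $i\in I$. Let $\varphi$ be a linear map of degree $\alpha_i$, defined on $\hat\h\oplus\n^+$ or on $\n^-$, which vanishes on almost all root spaces. In the trace of $[\ad f_i,\varphi]$ all terms cancel in pairs, except the one passing through $\hat\h$. So in the two cases we have
\begin{equation}\label{boundary}
\Tr_{\n^+}[\ad f_i,\varphi]\cdot e_i=\varphi(h_i),\qquad
\Tr_{\n^-}[\ad f_i,\varphi]=\alpha_i(\varphi(f_i)).
\end{equation}

\begin{lem}\label{trace1}
Let $u\in U_\beta$ be $\lambda$-singular, and put $x=uf_0$. Choose $\zeta\in\hat\h^*$ with $\zeta(h_0)=-2$ and $\zeta(h_i)=(\lambda-\rho)(h_i)$ for $i\in I$. Then
\[
T_+(z,x)=-(\zeta+\alpha_0)([z,x])\qquad\text{for all }z\in\hat\g_{\alpha_0+\beta}.
\]
\end{lem}

\begin{proof}
For the moment let $\zeta$ be any weight with $\zeta(h_0)=-2$, and let $u\in U_\beta$ be arbitrary. Let $\n^-\oplus\hat\h\oplus\n^+$ act on $U$ as on the Verma module of highest weight $\zeta$, and denote this action by a dot. Put
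\[
t_\zeta(z,u)=\Tr_{\n^+}\big(e\mapsto[z,(e\cdot u)f_0]\big).
\]

Now take $z\in\hat\g_{\alpha_0+\beta+\alpha_i}$, and define $c\in\C$ by $[z,uf_0]=ce_i$. For $b\in\hat\h\oplus\n^+$ put $\varphi(b)=[z,(b\cdot u)f_0]$. From $e\cdot f_iu=f_i(e\cdot u)+[e,f_i]\cdot u$ we get
\[
[z,(e\cdot f_iu)f_0]=[[z,f_i],(e\cdot u)f_0]+[\ad f_i,\varphi](e).
\]
By (\ref{boundary}) and the Jacobi identity,
\begin{align}
t_\zeta(z,f_iu)&=t_\zeta([z,f_i],u)+(\zeta-\beta)(h_i)\,c,\label{rec1}\\
[z,f_iuf_0]&=[[z,f_i],uf_0]-c\,h_i.\label{rec2}
\end{align}
By induction on the height of $\beta$, the number $t_\zeta(z,u)+\zeta([z,uf_0])$ is independent of $\zeta$. For $\beta=0$ this holds because $\zeta(h_0)$ is fixed.

For $\zeta=-\alpha_0$ we have $(e\cdot u)f_0=[e,uf_0]$, so $t_{-\alpha_0}(z,u)=-T_+(z,uf_0)$. For $\zeta$ and $u$ as in the statement we have $t_\zeta(z,u)=0$. Comparing the two cases proves the lemma.
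\end{proof}

Choose a real weight $\varrho\in\hat\h^*$ with $2\varrho(h_i)=a_{ii}$ for all $i\in I\sqcup\{0\}$.

\begin{lem}\label{trace2}
Let $\gamma\in\alpha_0+Q_+$, $x\in\hat\g_{-\gamma}$ and $z\in\hat\g_\gamma$. Then
\[
T_+(z,x)+T_-(z,x)+(\gamma-2\varrho)([z,x])=0 .
\]
\end{lem}

\begin{proof}
For $\gamma=\alpha_0$ all three terms vanish. Let $x\in\hat\g_{-\gamma}$ and $z\in\hat\g_{\gamma+\alpha_i}$, with $i\in I$. It suffices to show that the left side takes the same value on $(z,[f_i,x])$ as on $([z,f_i],x)$. Write $[z,x]=ce_i$ and $k=[[z,f_i],x]\in\hat\h$. We compute the difference term by term.

For $T_+$ it is $\gamma(h_i)c$, by (\ref{rec1}) with $\zeta=-\alpha_0$.

For $T_-$ it is $\Tr_{\n^-}[\ad f_i,\ad x\ad z]$, which equals $-\alpha_i(k)$ by (\ref{boundary}).

For the third term we use (\ref{rec2}) and $(\alpha_i-2\varrho)(h_i)=0$. The difference is
\[
(\gamma+\alpha_i-2\varrho)(k-ch_i)-(\gamma-2\varrho)(k)=\alpha_i(k)-\gamma(h_i)c .
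\]
The three differences add up to zero.
\end{proof}

\subsection{A vanishing property of singular vectors}

\begin{prop}\label{vanish}
Let $0\neq\beta\in Q_+$ be such that $-\beta$ is dominant, and let $\re\lambda\in\Ch$. If $u\in U_\beta$ is $\lambda$-singular, then $uv_{-\beta}=0$ in $V(-\beta)$.
\end{prop}

\begin{proof}
Choose a dominant $\nu$ with
\[
\nu(h_i)=-\beta(h_i)\quad(i\in I^+),\qquad 0<\nu(h_j)<2\re\lambda(h_j)\quad(j\in I^-).
\]
Form $\hat\g$ as in \ref{adjoin}, and put $x=uf_0$. Lemmas~\ref{trace1} and~\ref{trace2}, with $z=x^*$, give
\[
\xi(h_x)=0,\qquad\text{where }\ \xi=2\re\zeta+2\varrho+\alpha_0-\beta .
\]
On the other hand,
\begin{align*}
\xi(h_0)&=-\beta(h_0)\ge0,\\
\xi(h_i)&=2\re\lambda(h_i)>0&&(i\in I^+),\\
\xi(h_j)&=2\re\lambda(h_j)-\nu(h_j)-(\beta-\alpha_j)(h_j)>0&&(j\in I^-\cap\supp\beta).
\end{align*}
By Lemma~\ref{unitary}(2) for $\hat A$, this forces $x=0$. Hence $uv_\nu=0$.

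Finally, $\|uv_\nu\|^2$ is a polynomial in the numbers $\nu(h_j)$, $j\in I^-$. It vanishes on an open set, so it also vanishes for $\nu=-\beta$.
\end{proof}

\section{The imaginary factor}

\subsection{}
We can now state the first main result.

\begin{thm}\label{zerofree}
For every $\eta\in Q_+$, the polynomial $D^{\mathrm{im}}_\eta$ has no zero $\lambda$ with $\re\lambda\in X^\circ$.
\end{thm}

It is proved in Section~\ref{proof1}. Write $\mu\uparrow\lambda$ if $\mu$ is obtained from $\lambda$ by a sequence, possibly empty, of steps $\xi\mapsto s_\alpha\xi$ with $\alpha\in\Dre$ and $\xi(\alpha^\vee)\in\Z_{>0}$.

\begin{cor}\label{BGG}
Let $\re\lambda\in X^\circ$.
\begin{enumerate}
\item The Jantzen filtration of $M(\lambda)$, taken along a direction in $\Ch$, satisfies
\[
\sum_{k\ge1}\ch M(\lambda)^k=\sum_{\alpha\in\Dre,\ \lambda(\alpha^\vee)\in\Z_{>0}}\ch M(s_\alpha\lambda).
\]
\item $[M(\lambda):L(\mu)]\neq0$ if and only if $\mu\uparrow\lambda$. In this case $\Hom(M(\mu),M(\lambda))$ has dimension one.
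\item $\psi(u)\neq0$ for every nonzero $\lambda$-singular $u\in U_\beta$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Proposition~\ref{factor} and Theorem~\ref{zerofree}. Since $X^\circ$ is $W$-stable, induction on the height of $\lambda-\mu$ shows that $[M(\lambda):L(\mu)]\ne0$ implies $\mu\uparrow\lambda$. Conversely, if $\mu\uparrow\lambda$, then a product of elements $\theta_{\alpha,n}$ gives a map $M(\mu)\to M(\lambda)$, and $\psi$ equals $1$ on this product.

It remains to bound the dimension of the space of such maps. Choose $w$ with $\re w\mu\in\overline\Ch$. By Lemma~\ref{reflect}(2), the space embeds in $\Hom(M(w\mu),M(\lambda'))$ for some $\lambda'\in W\mu$. Then $\lambda'-w\mu\in Q_+$, while $\re(w\mu-\lambda')\in\sum_i\R_{\ge0}\alpha_i$. So $\lambda'=w\mu$, and the dimension is one.
\end{proof}

\subsection{Singular vectors at infinity}
For $\chi\in\h_\R^*$, put $\kk_\chi=\bigoplus_{\gamma>0}\ker B_\gamma(\chi)\subseteq\n^-$. The stabilizer of $\chi$ in the coadjoint representation is the subalgebra
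\[
\mathfrak s_\chi=\kk_\chi\oplus\h\oplus\sigma\kk_\chi ,
\]
and it is stable under $*$.

\begin{lem}\label{limit}
If $u\in U$ and $\partial_\chi(e)u=0$ for all $e\in\n^+$, then $u\in U(\kk_\chi)$.
\end{lem}

\begin{proof}
Choose a graded complement $\mathfrak m$ to $\kk_\chi$ in $\n^-$. Use PBW monomials with the factors from $\kk_\chi$ on the right, and filter $U$ by the degree in $\mathfrak m$. Since $\chi([\g,\kk_\chi])=0$, only factors from $\mathfrak m$ are removed in (\ref{linear}). So $\partial_\chi(e)$ lowers the filtration. On the associated graded space $S(\mathfrak m)\otimes U(\kk_\chi)$ it acts by the derivation of $S(\mathfrak m)$ given by $x\mapsto\chi([e,x])$. These derivations include all partial derivatives. Hence $u$ has degree zero in $\mathfrak m$.
\end{proof}

\begin{lem}\label{nonvanish}
Assume that every $\gamma$ with $\ker B_\gamma(\chi)\ne0$ lies in $\Dim$ and is not null. If $-\beta$ is dominant and $0\neq u\in U(\kk_\chi)\cap U_\beta$, then $uv_{-\beta}\neq0$.
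\end{lem}

\begin{proof}
Let $v$ be a unit vector of weight $-\beta$ in a unitary $\g$-module, and assume that $\sigma\kk_\chi$ kills $v$. By the PBW theorem for $\mathfrak s_\chi$, the number $\|uv\|^2$ is the value at $-\beta$ of the $S(\h)$-component of $u^*u$. So it does not depend on $v$, and it suffices to find one such $v$ with $uv\neq0$.

Let $d$ be the PBW degree of $u$. Regard its symbol as a symmetric tensor in $\kk_\chi^{\otimes d}$. Choose a nonzero component $t\in\g_{-\gamma_1}\otimes\dots\otimes\g_{-\gamma_d}$ of this tensor, so that $\sum_j\gamma_j=\beta$. Each $-\gamma_j$ is conjugate to a dominant weight $\nu_j$. Let $v_j\in V(\nu_j)$ be an extremal unit vector of weight $-\gamma_j$. Since $\Dim$ is $W$-stable, $v_j$ is killed by $\g_\gamma$ for all $\gamma\in\Dim$. Thus $v=v_1\otimes\dots\otimes v_d$ is a vector of the required kind.

For $x\in\g_{-\gamma_j}$ we have $\|xv_j\|^2=-\gamma_j(h_x)$. By Lemma~\ref{forms}(2), the map $x\mapsto xv_j$ is injective on $\g_{-\gamma_j}$. The component of $uv$ in $\bigotimes_jV(\nu_j)_{-2\gamma_j}$ is a nonzero multiple of the image of $t$ under the tensor product of these maps. So $uv\neq0$.
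\end{proof}

\subsection{Proof of Theorem~\ref{zerofree}}\label{proof1}
Let $p$ be an irreducible polynomial on $\h^*$, and let $0\neq\beta\in Q_+$. We call $(p,\beta)$ an \emph{imaginary pair} if
\begin{enumerate}
\item[(a)] $p^{\mathrm{top}}$ divides a product of polynomials $d_\gamma$ with $\gamma\in\Dim$;
\item[(b)] for every $\lambda$ in $Y=\{p=0\}$, the space $U_\beta$ contains a nonzero $\lambda$-singular element.
\end{enumerate}
For fixed $\beta$, the condition on $\lambda$ in (b) is Zariski closed. So every irreducible factor of $D_\eta^{\mathrm{im}}$ belongs to an imaginary pair with $\beta\le\eta$. We shall show that, for any imaginary pair, $p(\lambda)\neq0$ when $\re\lambda\in X^\circ$.

\smallskip
\emph{Step 1. We may assume that $-\beta$ is dominant.}
Let $i\in I^+$. By (a) and Lemma~\ref{forms}(1), the function $\lambda(h_i)$ is not constant on $Y$. So the points with $\lambda(h_i)\notin\Z$ are dense in $Y$. By Lemma~\ref{reflect}(1), $(p\circ s_i,s_i\beta)$ is again an imaginary pair. In particular $W\beta\subseteq Q_+$. Since $X^\circ$ is $W$-stable, we may take $\beta$ of minimal height in its orbit.

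\smallskip
\emph{Step 2. A real point at infinity.}
Let $Z$ be an irreducible component of $\{p^{\mathrm{top}}=0\}$, and fix $\xi_0\in\Ch$. For $\gamma\in\Dim$ and real $\xi$, the roots of $t\mapsto d_\gamma(\xi+t\xi_0)$ are real, because $B_\gamma(\xi_0)$ is definite. Since $\xi_0\notin Z$, each line $\xi+\C\xi_0$ meets $Z$. It follows that the real points of $Z$ project onto $\h_\R^*/\R\xi_0$. So they are not covered by countably many proper subvarieties of $Z$.

We can therefore choose a real point $0\neq\chi\in Z$ such that $d_\gamma(\chi)=0$ only for those roots $\gamma$ for which $d_\gamma$ vanishes on all of $Z$. By Lemma~\ref{forms}, these roots lie in $\Dim$. Moreover, either none of them is null, or all of them are multiples of a single $w\delta_S$.

Let $Y'\subseteq Y$ be the dense open set on which the space of $\lambda$-singular elements of $U_\beta$ has minimal dimension. The point $\chi$ defines a point at infinity of the projective closure of $Y$. So there are $\lambda_k\in Y'$ and $t_k\in\C$ with $t_k\to\infty$ and $\lambda_k/t_k\to\chi$. Choose $\lambda_k$-singular elements $u_k\in U_\beta$ of length one for some norm. After passing to a subsequence, they converge to an element $u\neq0$. Divide the equations $eu_km_{\lambda_k}=0$ by $t_k$ and pass to the limit. We get $\partial_\chi(e)u=0$ for all $e\in\n^+$. By Lemma~\ref{limit}, $u\in U(\kk_\chi)$.

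\smallskip
\emph{Step 3. $p(\lambda)\neq0$ when $\re\lambda\in\Ch$.}
Suppose that $Y$ contains a point $\lambda$ with $\re\lambda\in\Ch$.

Assume first that the roots of $\kk_\chi$ are multiples of $w\delta_S$. Then $\beta=nw\delta_S$ for some $n\ge1$. Both $-\beta$ and $-n\delta_S$ are dominant, so $\beta=n\delta_S$. The singular vector given by (b) therefore lies in a Verma module over the symmetrizable algebra attached to $S$. The Casimir operator of that algebra gives $\lambda(K_S)=0$. This contradicts $\re\lambda\in\Ch$.

Assume now that no root of $\kk_\chi$ is null. Over $Y'$, the singular elements of $U_\beta$ form a vector bundle. By Proposition~\ref{vanish}, its fibres kill $v_{-\beta}$ at the points whose real part is in $\Ch$. These points form a nonempty open subset of $Y'$ for the classical topology, hence a Zariski dense one. So all the fibres kill $v_{-\beta}$. In particular $u_kv_{-\beta}=0$ for all $k$, and thus $uv_{-\beta}=0$. This contradicts Lemma~\ref{nonvanish}.

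\smallskip
\emph{Step 4. From $\Ch$ to $X^\circ$.}
We use an argument of G\aa rding \cite{G}. Fix $\lambda_0$ with $\re\lambda_0\in\Ch$. For $\xi\in X^\circ$ consider the polynomial $t\mapsto p(\lambda_0+t\xi)$. Its leading coefficient $p^{\mathrm{top}}(\xi)$ is nonzero by Lemma~\ref{forms}(1), so its roots vary continuously with $\xi$. By Step 3 no root is purely imaginary, and for $\xi\in\Ch$ all roots have negative real part. As $X^\circ$ is connected, the latter holds for all $\xi\in X^\circ$. In particular $p(\lambda_0+\xi)\neq0$. Every $\lambda$ with $\re\lambda\in X^\circ$ can be written as such a sum $\lambda_0+\xi$, by taking $\re\lambda_0$ small. \qed

\section{The Kazhdan-Lusztig formula}

\subsection{}\label{integral}
Let $\re\lambda\in X^\circ$. Put $\Delta_+(\lambda)=\{\alpha\in\Dre\mid\lambda(\alpha^\vee)\in\Z\}$, and let $W(\lambda)$ be the group generated by the corresponding reflections. We recall some facts from \cite[\S 5.7]{MP}, where no symmetrizability is assumed. There is a subset $\Pi(\lambda)\subseteq\Delta_+(\lambda)$, possibly infinite, such that $(\alpha'(\alpha^\vee))_{\alpha,\alpha'\in\Pi(\lambda)}$ is a generalized Cartan matrix. Its Weyl group is $W(\lambda)$, and its positive real roots correspond bijectively to $\Delta_+(\lambda)$. Let $P_{y,w}$ be the Kazhdan-Lusztig polynomials of this Coxeter group.

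The real parts of the elements of $W(\lambda)\lambda$ are bounded above. So, after moving $\lambda$ within this orbit, we may assume that $\lambda(\alpha^\vee)\ge0$ for all $\alpha\in\Delta_+(\lambda)$. Then $W(\lambda)\lambda\subseteq\lambda-Q_+$, and the stabilizer $W_\lambda$ of $\lambda$ in $W(\lambda)$ is a finite standard parabolic subgroup.

\begin{thm}\label{KL}
Let $A$ be any Borcherds-Cartan matrix. Assume that $\re\lambda\in X^\circ$ and that $\lambda(\alpha^\vee)\geq0$ for all $\alpha\in\Delta_+(\lambda)$. Let $y\in W(\lambda)$. Then every irreducible subquotient of $M(y\lambda)$ has the form $L(w\lambda)$ with $w\in W(\lambda)$. If $w$ is the longest element of $wW_\lambda$, then
\[
[M(y\lambda):L(w\lambda)]=P_{y,w}(1).
\]
\end{thm}

The first assertion is contained in Corollary~\ref{BGG}. The formula is proved in Section~\ref{proof2}. From now on we fix $\lambda$ and $w$, and we put $\kappa=w\lambda$.

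\subsection{Sheaves on moment graphs}
Let $R$ be the completion of $S(\h)$ at the origin, with maximal ideal $\mathfrak m$. Let $\mathcal G$ be the finite set $\{\mu\in W(\lambda)\lambda\mid\kappa\uparrow\mu\}$. For $\mu\in\mathcal G$ and $\alpha\in\Dre$ with $\mu(\alpha^\vee)\in\Z_{>0}$ and $s_\alpha\mu\in\mathcal G$, we draw an edge $E:\mu\to s_\alpha\mu$ with label $\alpha^\vee$.

By a \emph{sheaf} $\F$ we mean a family of free $R$-modules $\F_\mu$ of finite rank, $\mu\in\mathcal G$, together with a map
\[
\F_\mu\to\F_E:=\F_{s_\alpha\mu}/\alpha^\vee\F_{s_\alpha\mu}
\]
for each edge $E:\mu\to s_\alpha\mu$. For $\mathcal U\subseteq\mathcal G$, let $\Gamma(\mathcal U)\subseteq\bigoplus_{\mu\in\mathcal U}\F_\mu$ consist of the families whose two images in $\F_E$ agree for each edge $E$ inside $\mathcal U$. Let $r_\mu:\F_\mu\to\bigoplus_E\F_E$ be the sum of the maps for the edges starting at $\mu$. Consider the following conditions.
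\begin{enumerate}
\item[(B1)] $\F_\kappa\cong R$.
\item[(B2)] For $\mu\neq\kappa$, the image of $r_\mu$ equals the image of $\Gamma(\{\mu'\in\mathcal G\mid\mu'\uparrow\mu,\ \mu'\ne\mu\})$ in $\bigoplus_E\F_E$.
\item[(B3)] For $\mu\neq\kappa$, we have $\ker r_\mu\subseteq\mathfrak m\F_\mu$.
\end{enumerate}

\begin{prop}[\cite{BM,KL2,Ku}]\label{BMP}
If $\F$ satisfies {\rm(B1)--(B3)}, then $\F_{y\lambda}$ has rank $P_{y,w}(1)$.
\end{prop}

\begin{proof}
Choose a finite subset $\Pi'\subseteq\Pi(\lambda)$ whose reflections generate a group containing $w$ and $W_\lambda$. Take the Kac-Moody group whose simple roots are a linearly independent copy of the $\alpha^\vee$, $\alpha\in\Pi'$. Let $X_w$ be the Schubert variety of $w$ in its partial flag variety of type $W_\lambda$. These varieties are defined for every generalized Cartan matrix, and the stalk of the intersection complex of $X_w$ at $y$ has total dimension $P_{y,w}(1)$ (\cite{KL2}, \cite[Chapter VII and \S 12.2]{Ku}).

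Let $T$ be the torus with character lattice $\sum_{i\in I^+}\Z h_i$. It acts on $X_w$ through the characters $\alpha^\vee$, $\alpha\in\Pi'$. Its weights on each Schubert cell are distinct positive real coroots, so they are pairwise non-proportional. The standard neighbourhood of the fixed point $y$ is contracted by one of the cocharacters $\pm y\rho$. So the theorem of \cite{BM} applies. The moment graph of $X_w$ is $\mathcal G$, via $y\mapsto y\lambda$.

That theorem says that the equivariant intersection cohomology stalks of $X_w$ form a sheaf satisfying the graded version of (B1)--(B3), and that their ranks are the dimensions of the ordinary stalks. By flatness, extension of scalars to $R$ preserves (B1)--(B3). These conditions determine $\F$ up to isomorphism, by induction starting from $\kappa$. Indeed, they make $\F_\mu$ the projective cover of a module which is already determined.
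\end{proof}

\subsection{Deformed projective modules}\label{deformed}
Consider the category of $\g\otimes R$-modules $M=\bigoplus_{\mu\in\lambda-Q_+}M_\mu$ in which $h\in\h$ acts on $M_\mu$ by the element $(\mu-\rho)(h)+h$ of $R$. It contains the Verma modules $M_R(\mu)=U\otimes R$ and their duals $\nabla_R(\mu)$. The contravariant form gives a map $S:M_R(\mu)\to\nabla_R(\mu)$. We use the following standard facts. Their proofs involve only the triangular decomposition and the fact that $D_\beta\neq0$ (\cite{RW}, and \cite{F1} for the deformed setting).
\begin{enumerate}
\item $\Ext^1(M_R(\mu'),\nabla_R(\mu))=0$. For $\mu'\neq\mu$ there is no nonzero map from $M_R(\mu')$ to $\nabla_R(\mu)$ or to $M_R(\mu)$.
\item Each $L(\mu')$ has a projective cover $P(\mu')$, which has a finite Verma flag. The functor $\Hom(P(\mu'),-)$ is a direct summand of $M\mapsto M_{\mu'}$. In particular it commutes with base change.
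\item The multiplicity of $M_R(\mu)$ in $P(\mu')$ and the rank of the free module $\Hom(P(\mu'),M_R(\mu))$ both equal $[M(\mu):L(\mu')]$.
\end{enumerate}
Applying (1) to the kernel of $P(\mu')\to M_R(\mu')$, we also get
\begin{enumerate}
\item[(4)] $\Ext^1(M_R(\mu'),M_R(\mu))=0$ unless $\mu'\neq\mu$ and $[M(\mu):L(\mu')]\neq0$.
\end{enumerate}

Put $P=P(\kappa)$. Its Verma flag may involve weights outside $W(\lambda)\lambda$. By Corollary~\ref{BGG}(2), those inside $W(\lambda)\lambda$ are exactly the elements of $\mathcal G$. Call $\mathcal U\subseteq\mathcal G$ \emph{open} if $\mu\in\mathcal U$, $\mu'\in\mathcal G$ and $\mu'\uparrow\mu$ imply $\mu'\in\mathcal U$. For open $\mathcal U$, fact (4) and Corollary~\ref{BGG}(2) allow us to reorder the flag so that the factors indexed by $\mathcal U$ are on top. We denote by $P_{\mathcal U}\subseteq P$ the submodule formed by the other factors.

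\subsection{Proof of Theorem~\ref{KL}}\label{proof2}
If $y\lambda\notin\mathcal G$, then $y\not\le w$ and both sides vanish. For $\mu\in\mathcal G$ put
\[
\F_\mu=\Hom(P,M_R(\mu))^*,
\]
where the star now denotes the $R$-dual. Let $E:\mu\to s_\alpha\mu$ be an edge, and let $n=\mu(\alpha^\vee)$. The polynomial $\theta_{\alpha,n}$ of Lemma~\ref{theta} defines a map
\[
\iota_\alpha:M_R(s_\alpha\mu)/\alpha^\vee\to M_R(\mu)/\alpha^\vee\qquad\text{with}\quad\psi\circ\iota_\alpha=\psi .
\]
Here $\psi$ is extended $R$-linearly to $U\otimes R$. Applying $\Hom(P,-)$ and transposing, we get a map $\F_\mu\to\F_E$. So $\F$ is a sheaf, and $\F_\mu$ has rank $[M(\mu):L(\kappa)]$. Condition (B1) is clear. By Proposition~\ref{BMP}, it remains to verify (B2) and (B3).

\smallskip
\emph{Step 1. The kernel of $r_\mu$.}
Let $S_P:\Hom(P,M_R(\mu))\to\Hom(P,\nabla_R(\mu))$ be the map induced by $S$, and let $S_P^t$ be its transpose. We claim that
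\begin{equation}\label{costalk}
\ker r_\mu=\operatorname{im}S_P^t .
\end{equation}
By Proposition~\ref{factor} and Theorem~\ref{zerofree}, the determinant of $S$ on $U_\beta\otimes R$ is a unit times
\[
\prod_\alpha(\alpha^\vee)^{N(\beta-\mu(\alpha^\vee)\alpha)},
\]
where $\alpha$ runs over the roots in $\Dre$ with $\mu(\alpha^\vee)\in\Z_{>0}$.

Localize at the prime $(\alpha^\vee)$ for one such root. The map $\iota_\alpha$ is defined whether or not $s_\alpha\mu\in\mathcal G$. Modulo $\alpha^\vee$, the kernel of $S$ contains the image of $\iota_\alpha$. In each weight, the dimension of this image equals the valuation of the determinant. So the kernel equals the image of $\iota_\alpha$, and $\alpha^\vee$ kills the cokernel of $S$. Both statements pass to $S_P$. Hence the localization of $\operatorname{im}S^t_P$ consists of the elements whose reduction modulo $\alpha^\vee$ vanishes on the image of $\Hom(P,\iota_\alpha)$. This is (\ref{costalk}) at the prime $(\alpha^\vee)$; note that $\Hom(P,M_R(s_\alpha\mu))=0$ if $s_\alpha\mu\notin\mathcal G$.

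At the other primes of height one, both sides of (\ref{costalk}) localize to the whole module. The module $\operatorname{im}S^t_P$ is free, and each $\F_E$ is free over $R/\alpha^\vee$. So each side is the intersection of its localizations at the primes of height one. This proves (\ref{costalk}).

\smallskip
\emph{Step 2. Condition {\rm(B3)}.}
Modulo $\mathfrak m$, the map $S_P$ factors through $\Hom(P,L(\mu))$, which is zero for $\mu\neq\kappa$. So (B3) follows from (\ref{costalk}).

\smallskip
\emph{Step 3. Sections coming from $P$.}
Define $\epsilon_\mu:P\to\F_\mu$ by $\epsilon_\mu(x)(\phi)=\psi(\phi(x))$. Since $\psi\circ\iota_\alpha=\psi$, these maps combine to a map $\epsilon:P\to\Gamma(\mathcal G)$.

Each $\epsilon_\mu$ is surjective. By Nakayama's lemma, it suffices to show that $\psi\circ\phi\neq0$ for every nonzero map $\phi:P\to M(\mu)$. The image of $\phi$ contains a nonzero singular weight vector, so this follows from Corollary~\ref{BGG}(3).

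Next we show, by induction on the size of $\mathcal U$, that $P\to\Gamma(\mathcal U)$ is surjective for every open $\mathcal U$. Write $\mathcal U=\mathcal U'\sqcup\{\mu\}$ with $\mathcal U'$ open. By the induction hypothesis, it suffices to lift a section which vanishes on $\mathcal U'$. Such a section is an element of $\ker r_\mu$. By \ref{deformed}(1), the sections in $\epsilon(P_{\mathcal U'})$ vanish on $\mathcal U'$. So by (\ref{costalk}) it suffices to show that $\epsilon_\mu(P_{\mathcal U'})=\operatorname{im}S^t_P$.

We have $P_{\mathcal U'}/P_{\mathcal U}=M_R(\mu)\otimes_RF$ for a free $R$-module $F$. By \ref{deformed}(1), restriction identifies $\Hom(P,\nabla_R(\mu))$ with $F^*$. A map $\phi:P\to M_R(\mu)$ kills $P_{\mathcal U}$. On $M_R(\mu)\otimes F$ it induces $1\otimes\ell$, where $\ell=S_P(\phi)\in F^*$. Hence, if $x\in P_{\mathcal U'}$ lifts $m\otimes t$, then $\epsilon_\mu(x)=\psi(m)S^t_P(t)$. This gives the required equality.

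\smallskip
\emph{Step 4. Condition {\rm(B2)}.}
By Step 3, both images in (B2) coincide with the image of $P$ in $\bigoplus_E\F_E$. \qed

\section{Comments}\label{comments}

{\bf 1.}
The factor $D_\beta^{\mathrm{im}}$ is nonlinear already in rank three. Let the Dynkin diagram be a triangle, let $b_{ij}=-a_{ij}$, and let $\gamma=\alpha_1+\alpha_2+\alpha_3$. A direct computation gives $d_\gamma=m_1m_2+m_2m_3+m_3m_1$, where
\[
m_i=b_{ji}b_{ki}h_i+b_{ij}b_{ki}h_j+b_{ik}b_{ji}h_k,\qquad\{i,j,k\}=\{1,2,3\}.
\]
The determinant of the three linear forms $m_i$ is $(b_{12}b_{23}b_{31}-b_{21}b_{32}b_{13})^2$. So $d_\gamma$ is an irreducible quadric exactly when $A$ is not symmetrizable.

{\bf 2.}
The multiplicities in Theorem~\ref{KL} depend only on the submatrix on $I^+$ and on the numbers $\lambda(h_i)$ for $i\in I^+$. This is an analogue, for the Kazhdan-Lusztig basis of the Grothendieck group, of the independence theorem of \cite{LL}.

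{\bf 3.}
We have not treated weights whose real part lies outside $X^\circ$. These include the weights of negative level, and the weights with $\lambda(h_j)=0$ for some $j\in I^-$, which appear in \cite{N}. For them one would like to know $D_\beta^{\mathrm{im}}$ itself. We propose the following formula, which we have not proved.

{\bf Conjecture.} Let $2\varrho(h_i)=a_{ii}$. There are real skew-symmetric forms $\Omega_\gamma$ on the spaces $\g_{-\gamma}$ such that, up to a constant,
\[
D_\beta(\lambda)=\prod_{\gamma>0}\prod_{n\ge1}\det\Big(B_\gamma\big(\lambda-\rho+\varrho-\tfrac n2\gamma\big)+n\,\Omega_\gamma\Big)^{N(\beta-n\gamma)}.
\]
For symmetrizable $A$ this holds with $\Omega_\gamma=0$, by \cite{KK}.

\end{document}
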